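\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\Gd}{G^{\rm dr}}
\newcommand{\RT}{R^{\mathsf T}}
\newcommand{\Op}{O_\prec}
\newcommand{\Dp}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\NS}{\Theta^{\rm NS}}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\begin{center}
{\Large\sc How a KdV soliton gas diffuses}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
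\end{center}

\bigskip

On large scales, a gas of Korteweg--de Vries (KdV) solitons is described by the kinetic equation of Zakharov and El. For a gas that varies over a length $\ell$, the first correction is of relative order $1/\ell$, the order of diffusion. Two incompatible forms have been proposed for it: the Navier--Stokes equation of generalised hydrodynamics, and a reversible evolution driven by long-range correlations. We compute this correction rigorously. The gas starts in a generalised Gibbs state of multi-soliton fields, held in a slowly varying potential, and is then released. Neither the density nor the potential is assumed small. For every conserved density we find the mean profile with error $O(\ell^{-3/2+\delta})$, uniformly in time. The correction is an explicit quadratic expression in the propagator of the linearised kinetic equation. It agrees with Navier--Stokes to second order in time. For every gas in our class there are places where it differs at third order, so the Navier--Stokes equation fails for KdV out of equilibrium. The proof follows the effect of adding one soliton to the tau function, which yields an exact, fluctuating form of the thermodynamic Bethe ansatz.

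\tableofcontents

\section{Introduction}

{\em Soliton gases---} The KdV equation
\begin{equation}
\p_tu+6u\p_xu+\p_x^3u=0
\end{equation}
has solutions made of any number of solitons. An isolated soliton with spectral parameter $\chi>0$ has velocity $4\chi^2$. A collision with a soliton $\chi'$ displaces it by $\pm G(\chi,\chi')/\chi$, where
\begin{equation}
G(\chi,\chi')=\log\Big|\frac{\chi+\chi'}{\chi-\chi'}\Big|.
\end{equation}
When solitons fill a region of length $\ell\gg1$ at finite density, their density of states $\rho(\chi,x,t)$, with $x$ and $t$ in units of $\ell$, is predicted \cite{Zak,El,EK} to obey
\begin{equation}\label{kinetic}
\p_t\rho+\p_x(v\rho)=0,\qquad
v(\chi)=4\chi^2+\frac1\chi\int G(\chi,\chi')\rho(\chi')\big(v(\chi)-v(\chi')\big)\dd\chi'.
\end{equation}
This is the Euler equation of generalised hydrodynamics (GHD) \cite{CDY,BCDF} for KdV \cite{BDE}.

\medskip\noindent
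{\em The diffusive scale---} De Nardis, Bernard and Doyon \cite{DBD} computed the Green--Kubo coefficients of integrable models by a form-factor expansion. They proposed a Navier--Stokes term of order $1/\ell$ on the right-hand side of \eqref{kinetic}. H\"ubner, Biagetti, De Nardis and Doyon \cite{HBDD} later argued that this term is correct only in linear response. In their theory the term of order $1/\ell$ is fixed by the ballistic transport of initial fluctuations, and it is reversible. Deciding between the two requires the mean field at macroscopic times with an error $o(1/\ell)$. Equivalently, one must count the solitons on one side of a point with a mean error $o(1)$, although this number fluctuates by $\sqrt\ell$.

Doyon \cite{Doy} recently assigned positions to the solitons of a multi-soliton field and showed that, under density conditions, they determine the field locally. He proposed local-equilibrium measures on multi-soliton fields, and raised the problem of deriving their hydrodynamics at the Euler scale and beyond. We solve it here to diffusive order, for a natural class of local-equilibrium states.

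\medskip\noindent
{\em Results---} Our initial state is an arbitrary generalised Gibbs state with a continuous weight on a compact interval of spectral parameters, placed in a confining potential $U(x/\ell)$ coupled to $u$. Let $Q_h(x,t)$ be the height function of the conserved charge $\sum_ih(\chi_i)$ at the point $(\ell x,\ell t)$. Our main result, Theorem \ref{main}, is
\begin{equation}\label{introres}
\E\,Q_h(x,t)=\ell\int hN\,\dd\chi+\int h^{\rm dr}\,\Theta\,\dd\chi+O(\ell^{-1/2+\delta})
\end{equation}
for every $\delta>0$, uniformly in $(x,t)\in\R^2$. Here $\p_xN$ solves \eqref{kinetic}, $h^{\rm dr}$ is the dressing of $h$, and $\Theta$ is given in closed form by \eqref{Theta}. On the way we obtain the two-point functions at all pairs of macroscopic points (Theorem \ref{euler}). Theorem \ref{failure} shows that $\The\!$\negthinspace{} differs from the Navier--Stokes prediction, with an explicit discrepancy at order $t^3$.

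\medskip\noindent
{\em Literature remarks---} For hard rods, the Navier--Stokes correction was studied rigorously by Boldrighini and Suhov \cite{BS}, and diffusive equilibrium fluctuations by Ferrari and Olla \cite{FO}. The reversible equation was derived from the explicit hard-rod trajectories in \cite{HBDD2}. We know of no derivation of the order $1/\ell$ out of equilibrium for an integrable partial differential equation. Euler-scale limits are known for the box-ball system \cite{CS} and, at small density, for the Toda lattice \cite{AN2}. The equilibrium fluctuations of the Toda lattice are obtained in \cite{AN1}. Both Toda papers build on Aggarwal's scattering relation for localised Lax eigenvectors \cite{Agg}. Deterministic solutions with many solitons have been analysed by variational \cite{LL} and Riemann--Hilbert \cite{GGJMM} methods.

Several of our ingredients have earlier sources. The thermodynamic Bethe ansatz (TBA) for KdV was proposed in \cite{BDE}, and the solution of GHD by height functions is from \cite{HD}. Two-point functions of the type found in Theorem \ref{euler} were predicted in \cite{Doy18,DPSY}. The idea that ballistic fluctuations cause diffusion is from \cite{GHKV,MDY}; see also \cite{Noise}. Squared eigenfunctions are used as a microscopic density of states in \cite{BCSR}. The reading of a tau function as an Ising partition function is due to Loutsenko and Spiridonov \cite{LS}. We use the Georgii--Nguyen--Zessin identity \cite{Geo,NZ}, and our moment bound is of the type introduced by Chatterjee \cite{Cha}. We need neither soliton positions nor localisation, and we do not use the theorems of \cite{Doy}.

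\medskip\noindent
{\em Organisation of the paper---} Section \ref{secsetup} defines the gas and recalls the hydrodynamic predictions. Section \ref{sectau} contains the lemmas on tau functions. The theorems are stated in Section \ref{secmain}, interpreted in Section \ref{secdisc} and proved in Section \ref{secproofs}. Section \ref{secconc} lists what remains open.

\medskip\noindent
{\em Notation---} We fix $\Sigma=[\chi_-,\chi_+]$ with $0<\chi_-<\chi_+$. Spectral integrals are over $\Sigma$, and $(f,g)=\int fg\,\dd\chi$. Functions on $\Sigma$ also act as multiplication operators, and $\chi$ also denotes the identity function. We write $G$ for the integral operator, $G_\chi=G(\chi,\cdot)$ and $G_{ij}=G(\chi_i,\chi_j)$. We set $G(\chi,\chi)=0$ and $\sgn0=0$.

A {\em test function} is a Borel function that lies in $L^q(\Sigma)$ for all $q<\infty$. Estimates are uniform over families of test functions bounded in each $L^q$, such as $\{G_\chi\}$. For a random variable $X$ and a deterministic $b>0$, we write $X\prec b$ or $X=\Op(b)$ if
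\[
\|X\|_m:=(\E|X|^m)^{1/m}\le C_{m,\delta}\,\ell^\delta\,b\qquad\text{for all }m\ge1,\ \delta>0,\ \ell\ge1,
\]
uniformly in all deterministic parameters. By the inequalities of H\"older and Minkowski, such bounds can be multiplied and integrated. They also survive a maximum over polynomially many terms.

\section{Statement of the problem and overview of the main results}\label{secsetup}

\subsection{Background: multi-soliton fields and conserved densities}

A configuration $\omega$ is a finite set of pairs $(\chi_i,c_i)\in\Sigma\times\R$ with distinct $\chi_i$. The numbers $c_i/\chi_i$ are the impact parameters of \cite{Doy}. For a Borel function $V:\Sigma\to\R$, set
\begin{equation}\label{Phi}
\Phi(V)=\frac12\log\sum_{\sigma_i=\pm1}\exp\Big(\sum_i\sigma_i\big(V(\chi_i)-c_i\big)-\frac12\sum_{i<j}\sigma_i\sigma_jG_{ij}\Big).
\end{equation}
The classical multi-soliton formula \cite{GGKM} then reads
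\begin{equation}
u(x,t)=4\p_x^2\Phi(V_{x,t}),\qquad V_{x,t}(\chi)=\chi x-4\chi^3t.
\end{equation}
The summands in \eqref{Phi} define a probability measure on the spins $\sigma_i$. We call $m_i(V)$ the mean of $\sigma_i$. Let $\p_h$ be the derivative with respect to $V$ in the direction $h$, and $\p_x$ the derivative in the direction of the identity function. Then $\p_h\Phi=\frac12\sum_ih(\chi_i)m_i$.

The conserved densities are $q_h(x,t)=\p_x\p_h\Phi(V_{x,t})$, with $\int q_h\,\dd x=\sum_ih(\chi_i)$. In terms of the normalised bound states $\psi_i$ of $-\p_x^2-u$, one has $q_h=\sum_ih(\chi_i)\psi_i^2$. Odd powers of $\chi$ give the polynomial conserved densities \cite{GGKM}; for instance $q_\chi=u/4$ and $q_{\chi^3}=(3u^2+\p_x^2u)/16$. The $q_h$ are even under the joint reversal of space and time, which is the gauge required in \cite{DBD}. We study the heights
\begin{equation}
Q_h(x,t)=\p_h\Phi(\ell V_{x,t})=\frac12\int\sgn(\ell x-x')\,q_h(x',\ell t)\,\dd x'.
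\end{equation}

\subsection{The local-equilibrium state}

Fix a continuous function $w:\Sigma\to\R$ and a smooth function $U:\R\to\R$. We assume that $U(y)=\gamma|y|$ for $|y|\ge y_0$, for some $\gamma,y_0>0$. The configuration is drawn from the grand canonical measure
\begin{equation}\label{measure}
\frac1{\mathcal Z}\bigoplus_{M\ge0}\frac1{M!}\,\re^{-\mathcal U}\prod_{i=1}^M\re^{w(\chi_i)}\dd\chi_i\,\dd c_i,\qquad
\mathcal U=\frac14\int U(x/\ell)\,u(x,0)\,\dd x.
\end{equation}
Lemma \ref{intensity} shows that $\mathcal Z<\infty$. Without $\mathcal U$, the weight is invariant under the KdV flow. The measure has the form proposed in \cite[Sec.~7]{Doy}, with one-soliton weight $\re^{w(\chi)-\chi U(x/\ell)}$, except that the potential acts on the field itself. Constants below may depend on $\Sigma$, $w$ and $U$.

\subsection{The Euler scale}\label{seceuler}

\begin{lemma}[Dressing]\label{dressing}
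Let $n$ be measurable with $0\le n\le n_*$. The operators $R=(1+Gn)^{-1}$ and $\RT=(1+nG)^{-1}$ exist on $L^2(\Sigma)$, and
\[
\|Rh-h\|_{L^\infty}+\|\RT h-h\|_{L^\infty}\le C(n_*)\|h\|_{L^2}.
\]
The function $R\chi$ is continuous and strictly positive. The kernel of $\Gd=RG$ is symmetric, and strictly positive off the diagonal.
\end{lemma}

We write $h^{\rm dr}=Rh$, and associate with $n$ the functions
\begin{equation}\label{pv}
p=R\chi,\qquad\rho=np,\qquad v=R(4\chi^3)/p.
\end{equation}
Thus $p=\chi-G\rho$, and $v$ solves the integral equation in \eqref{kinetic}. Lemma \ref{dressing} is proved in Section \ref{pfdress}. There we also show that \eqref{TBA} and \eqref{fixed} below have unique solutions in $C(\Sigma)$, depending smoothly on $y$ and on $(x,t)$.

At time zero, the occupation function $n_y$ at the point $y$ solves the TBA equation
\begin{equation}\label{TBA}
\log n_y+Gn_y=w-U(y)\chi.
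\end{equation}
The objects built from $n_y$ are written $R_y$, $\Gd_y$, $p_y$, $\rho_y$ and $v_y$. Differentiating \eqref{TBA} gives
\begin{equation}\label{hydrostatic}
\p_yn_y=-U'(y)\rho_y.
\end{equation}
Since $n_y\le\re^{w-U(y)\chi}$ decays exponentially, $p_y\to\chi$ as $|y|\to\infty$. Hence $p_y$ is bounded above and away from zero. The density can be as close to condensation as one likes. Indeed, any continuous $\rho>0$ with $G\rho<\chi$ equals $\rho_0$ for some $w$: take $n_0=\rho/(\chi-G\rho)$ in \eqref{TBA}.

Put $N_y=\frac12\int\sgn(y-y')\rho_{y'}\dd y'$ and $z_y=y\chi-GN_y$. Then $\p_yz_y=p_y$, so $y\mapsto z_y(\chi)$ is a diffeomorphism of $\R$. Define $\nu$ and $\mathcal N$ by
\[
\nu\big(\chi,z_y(\chi)\big)=n_y(\chi),\qquad\mathcal N(\chi,c)=\frac12\int\sgn(c-c')\,\nu(\chi,c')\,\dd c'.
\]
By \eqref{hydrostatic}, $\p_c\log\nu=-U'(y)$ at $c=z_y(\chi)$. Thus $\nu\le C\re^{-\gamma|c|}$, and $\p_c^2\log\nu$ is bounded.

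We label space-time points by $V=V_{x,t}$. A subscript $y$ stands for $V_{y,0}$. Following \cite{HD}, define $z_V$, $N_V$ and $n_V$ by
\begin{equation}\label{fixed}
z_V+GN_V=V,\qquad N_V(\chi)=\mathcal N\big(\chi,z_V(\chi)\big),\qquad n_V(\chi)=\nu\big(\chi,z_V(\chi)\big).
\end{equation}
This agrees with the previous definitions at $t=0$. Differentiation gives $\p_xz_V=p_V$ and $\p_tz_V=-p_Vv_V$. Hence $\p_xN_V=\rho_V$ and $\p_tN_V=-\rho_Vv_V$, so $\rho_V$ solves \eqref{kinetic}.

Finally, define $Y_V(\chi)$ as the point $y$ with $z_y(\chi)=z_V(\chi)$. It is the starting point of the characteristic $\dot x=v(\chi)$ that passes through $(x,t)$. Both $n(\chi)$ and $N(\chi)$ are constant along this characteristic.

\subsection{The Navier--Stokes prediction}

In our notation, the equation of \cite{DBD} is $\p_t\rho+\p_x(v\rho)=\ell^{-1}\p_x(\RT\mathcal J)$, with
\begin{equation}
\mathcal J(\chi)=\frac{n(\chi)}2\int\rho(\chi')\,|v(\chi)-v(\chi')|\,\Gd(\chi,\chi')^2\Big(\frac{\p_x\log n}{p}(\chi)-\frac{\p_x\log n}{p}(\chi')\Big)\dd\chi'.
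\end{equation}
Expand the height of its solution as $N+\ell^{-1}\RT\NS+\cdots$. Variations of \eqref{pv} satisfy $(1+nG)\delta(v\rho)=v(1+nG)\delta\rho$. So the first-order equation is $(\p_t+v\p_x)\NS=\mathcal J$, with $\NS=0$ at $t=0$.

Let $x(s)$ be the $\chi$-characteristic that starts at $y$. Along it, write $Y_s=Y_{V_{x(s),s}}$ and $a_s=R_{V_{x(s),s}}G_\chi$. We have $(\p_x\log n)/p=-U'(Y_s)$. Also $\rho(\chi')(v(\chi)-v(\chi'))=\rho_{Y_s(\chi')}(\chi')\dot Y_s(\chi')$, because both sides equal $\dd N(\chi')/\dd s$. For $t\ge0$ the prediction is therefore
\begin{equation}\label{NS}
\NS=\frac{n_y(\chi)}2\int\dd\chi'\int_0^t\big(U'(Y_s)-U'(y)\big)\,\rho_{Y_s}\,a_s^2\,|\dot Y_s|\,\dd s,
\end{equation}
where the integrand is evaluated at $\chi'$. We will show that the true correction is a similar average of $U'(y')-U'(y)$ over initial positions $y'$, but with a different weight.

\section{Tau functions and the addition of a soliton}\label{sectau}

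In this section $V$ is an arbitrary deterministic Borel function.

\begin{lemma}[Spin correlations]\label{spins}
Distinct spins have non-positive covariance. Moreover $\p_xm_i\ge0$, and
\[
0\le\p_h^2\Phi\le\sum_ih(\chi_i)^2(1-m_i^2).
\]
\end{lemma}

\begin{proof}
Let $L_{ij}=e_ie_j/(\chi_i+\chi_j)$, where $e_i=\sqrt{2\chi_i}\exp(V(\chi_i)-c_i+\frac12\sum_{j\ne i}G_{ij})$. This matrix is positive semi-definite. By Cauchy's determinant formula, the weight of $\sigma$ in \eqref{Phi} is proportional to the principal minor of $L$ on $\{i:\sigma_i=1\}$. Put $\Pi=L(1+L)^{-1}$, so that $0\le\Pi\le1$. Differentiating $\log\det(1+L)$ gives
\[
m_i=2\Pi_{ii}-1,\qquad\Cov(\sigma_i,\sigma_j)=4(\delta_{ij}\Pi_{ii}-\Pi_{ij}^2).
\]
Since $\Pi^2\le\Pi$, we have $\sum_{j\ne i}|\Cov(\sigma_i,\sigma_j)|\le\Var\sigma_i=1-m_i^2$. This bounds $\p_h^2\Phi=\frac12\Var\sum_ih(\chi_i)\sigma_i$ as stated. Finally $\p_xL=ee^{\mathsf T}$, so $\p_x\Pi=(1+L)^{-1}ee^{\mathsf T}(1+L)^{-1}\ge0$.
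\end{proof}

Let $\Dp F=F(\omega\cup\{(\chi,c)\})-F(\omega)$ be the effect of adding a soliton $(\chi,c)$, where $\chi\notin\{\chi_i\}$. Set $A_\chi\Phi(V)=\frac12\sum_\pm\Phi(V\pm G_\chi/2)$ and
\begin{equation}\label{Z}
Z_\chi(V)=V(\chi)-\Phi(V+\tfrac12G_\chi)+\Phi(V-\tfrac12G_\chi)=V(\chi)-\int_{-1/2}^{1/2}\p_{G_\chi}\Phi(V+sG_\chi)\,\dd s.
\end{equation}

\begin{lemma}[Adding a soliton]\label{adding}
We have
\begin{equation}\label{add}
\Dp\Phi(V)=(A_\chi-1)\Phi(V)+\tfrac12\log\big(2\cosh(Z_\chi(V)-c)\big),
\end{equation}
and the mean of the added spin is $\tanh(Z_\chi(V)-c)$. For distinct $\chi,\chi'\notin\{\chi_i\}$,
\begin{equation}\label{mono}
0\le\p_xZ_\chi\le\chi,\qquad0\le Z_\chi(V+G_{\chi'})-Z_\chi(V)\le G(\chi,\chi').
\end{equation}
\end{lemma}

\begin{proof}
Fixing the added spin at $\sigma$ produces a factor $\re^{\sigma(V(\chi)-c)}$ and replaces $V$ by $V-\sigma G_\chi/2$. This gives the first two claims. Now add a soliton with parameter $\chi'$ and condition on its spin. Non-positive covariance shows that $m_i(V+G_{\chi'})\ge m_i(V)$, for every configuration and every $V$. Apply this inequality and $\p_xm_i\ge0$ to the added soliton $(\chi,c)$ to get the lower bounds in \eqref{mono}. Apply them to the solitons of $\omega$ in the integral \eqref{Z}, where $G\ge0$, to get the upper bounds.
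\end{proof}

\begin{lemma}[Conditional intensity]\label{intensity}
Let $\lambda(\chi,c)=\exp(w(\chi)-\Dp\mathcal U)$. Then
\begin{equation}\label{Uform}
\mathcal U=\frac1\ell\int U''(y)\Big(\Phi(\ell V_{y,0})+\frac14\sum_{i<j}G_{ij}\Big)\dd y,\qquad\lambda(\chi,c)\le C\re^{-\gamma|c|/\ell}
\end{equation}
for every configuration. In particular $\mathcal Z<\infty$. For $f$ non-negative or integrable,
\begin{equation}\label{GNZ}
\E\sum_if\big(\chi_i,c_i,\omega\setminus\{(\chi_i,c_i)\}\big)=\iint\E\big[\lambda(\chi,c)f(\chi,c,\omega)\big]\dd\chi\,\dd c.
\end{equation}
\end{lemma}

\begin{proof}
We have $U(y)=\frac12\int|y-y'|U''(y')\dd y'$ and $\int U''=2\gamma$. As $x\to\pm\infty$, the function $\Phi(V_{x,0})$ has the asymptotes $\pm\frac12\sum_i(\chi_ix-c_i)-\frac14\sum_{i<j}G_{ij}$. Two integrations by parts give the formula for $\mathcal U$.

Let $\Psi(x)=\Dp\Phi(V_{x,0})+\frac14\sum_jG(\chi,\chi_j)$. Its asymptotes are $\pm\frac12(\chi x-c)$. By Lemma \ref{spins}, $s\mapsto\p_x\Phi(V+sG_\chi)$ is non-decreasing. Its increase over $[-\frac12,\frac12]$ is $\chi-\p_xZ_\chi$. So \eqref{add} gives
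\[
|\Psi'|\le\tfrac12(\chi-\p_xZ_\chi)+\tfrac12\p_xZ_\chi=\chi/2.
\]
Hence $\Psi$ lies above both asymptotes, and $\Psi(0)\ge|c|/2$. It follows that $\Dp\mathcal U\ge2\gamma\Psi(0)/\ell-C\ge\gamma|c|/\ell-C$. Adding the solitons one at a time bounds the density in \eqref{measure} by $\prod_iC\re^{-\gamma|c_i|/\ell}$. The identity \eqref{GNZ} follows by relabelling the integration variables.
\end{proof}

Iterating \eqref{GNZ} bounds a sum over $l$ distinct solitons by an integral over $l$ added solitons, with weight $\prod_jC\re^{-\gamma|c_j|/\ell}$. In particular $\sum_i|h(\chi_i)|\prec\ell$ for test functions $h$. Second derivatives of $\Phi$ are much smaller.

\begin{lemma}[Bound on second derivatives]\label{hessian}
For test functions $a$ and $b$, we have $\p_a\p_b\Phi(V)\prec1$, uniformly in $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{spins} and Cauchy--Schwarz, it suffices to bound the moments of $\sum_ia(\chi_i)^2(1-m_i^2)$. Expand a power of this sum and use $0\le1-m_i^2\le1$. By \eqref{GNZ}, we must bound terms
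\[
\int\prod_{j=1}^la(\chi_j)^{2k_j}\dd\chi_j\ \E\int\prod_{j=1}^l(1-m_j^2)\,\dd c_j,
\]
where $j$ now labels $l$ solitons added to $\omega$. Given the other added spins, the mean of $\sigma_j$ is
\[
\tanh\Big(Z_{\chi_j}\Big(V-\frac12\sum_{i\ne j}\sigma_iG_{\chi_i}\Big)-c_j\Big),
\]
with $Z$ computed from $\omega$. By \eqref{mono}, all these values of $Z$ lie in an interval $I_j$ of length at most $\sum_{i\ne j}G_{ij}$. This interval does not depend on $c_1,\dots,c_l$. Hence $1-m_j^2\le\sech^2{\rm dist}(c_j,I_j)$, and the integral over the $c_j$ is at most $\prod_j(2+\sum_{i\ne j}G_{ij})$. H\"older's inequality completes the proof.
\end{proof}

By Lemma \ref{hessian} and \eqref{Z},
\begin{equation}\label{small}
(A_\chi-1)\Phi\prec1,\qquad Z_\chi(V)=V(\chi)-\p_{G_\chi}\Phi(V)+\Op(1).
\end{equation}
Differentiating \eqref{add} gives
\begin{equation}\label{addh}
\Dp\,\p_h\Phi=(A_\chi-1)\p_h\Phi+\tfrac12\tanh(Z_\chi-c)\,\p_hZ_\chi\prec1+|h(\chi)|.
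\end{equation}

\section{Main results}\label{secmain}

The gas is distributed according to \eqref{measure}, and $h,k$ are test functions. For $V=V_{x,t}$ and $y\in\R$, define the function on $\Sigma$
\begin{equation}\label{K}
K^{V,h}_y=R_y(1+Gn_V)\big[\tfrac12\sgn(Y_V-y)\,R_Vh\big].
\end{equation}

\begin{theorem}[Kinetic equation and two-point functions]\label{euler}
Let $V=V_{x,t}$ and $V'=V_{x',t'}$. For all $m\ge1$ and $\delta>0$, uniformly in both points,
\begin{gather*}
\big\|Q_h(x,t)-\ell\,(h,N_V)\big\|_m=O(\ell^{1/2+\delta}),\\
\Cov\big(Q_h(x,t),Q_k(x',t')\big)=\ell\int\big(K_y^{V,h},\rho_yK_y^{V',k}\big)\dd y+O(\ell^{1/2+\delta}).
\end{gather*}
\end{theorem}

At $t=0$ we have $K^{V,h}_y=\frac12\sgn(x-y)R_yh$. So the initial densities are delta-correlated on the macroscopic scale, as local equilibrium requires.

We now define the correction. Fix $V=V_{x,t}$ and $\chi$, and put $y=Y_V(\chi)$ and $a=R_VG_\chi$. For $y'\in\R$, define the functions on $\Sigma$
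\begin{equation}\label{S}
s_{y'}=\tfrac12\sgn(Y_V-y')-\tfrac12\sgn(y-y'),\qquad
S_{y'}=s_{y'}a+\Gd_{y'}\big[(n_V-n_{y'})\,s_{y'}a\big].
\end{equation}
Then set
\begin{equation}\label{Theta}
\boxed{\ \Theta_V(\chi)=\frac{n_V(\chi)}2\iint\big(U'(y')-U'(y)\big)\,\rho_{y'}(\chi')\,S_{y'}(\chi')^2\,\dd\chi'\,\dd y'.\ }
\end{equation}

\begin{theorem}[The diffusive correction]\label{main}
For every $\delta>0$, uniformly in $(x,t)\in\R^2$,
\[
\E\,Q_h(x,t)=\ell\,(h,N_V)+(R_Vh,\Theta_V)+O(\ell^{-1/2+\delta}).
\]
Consequently, for every Schwartz function $f$, uniformly in $t$,
\[
\int f(x)\,\E\,q_h(\ell x,\ell t)\,\dd x=\int f(x)\,(h,\rho_V)\,\dd x-\frac1\ell\int f'(x)\,(R_Vh,\Theta_V)\,\dd x+O(\ell^{-3/2+\delta}).
\]
\end{theorem}

\begin{theorem}[Failure of the Navier--Stokes equation]\label{failure}
Fix $y$ and $\chi$. Evaluate $\Theta$ and $\NS$ at $\chi$, at time $t>0$ on the $\chi$-characteristic from $y$. Put $\upsilon(\chi')=v_y(\chi)-v_y(\chi')$. As $t\to0^+$, both equal
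\begin{equation}\label{tsquare}
\frac{t^2}4\,n_y(\chi)\,U''(y)\int\rho_y(\chi')\,\Gd_y(\chi,\chi')^2\,\upsilon(\chi')\,|\upsilon(\chi')|\,\dd\chi'+O(t^3).
\end{equation}
If $\chi$ maximises $v_y$, then
\begin{equation}\label{tcube}
\Theta-\NS=\frac{t^3}{12}\,n_y(\chi)\,U'(y)\,U''(y)\,\Gamma+O(t^4),
\end{equation}
where, with $\upsilon_j=\upsilon(\chi_j)$,
\[
\Gamma=\iint\rho_y(\chi_1)\rho_y(\chi_2)\,\Gd_y(\chi,\chi_1)\Gd_y(\chi_1,\chi_2)\Gd_y(\chi_2,\chi)\,\min(\upsilon_1,\upsilon_2)(\upsilon_1-\upsilon_2)^2\,\dd\chi_1\dd\chi_2>0.
\]
\end{theorem}

The function $U'^2$ takes both values $0$ and $\gamma^2$, so there is always a point $y$ with $U'(y)U''(y)\ne0$. Both corrections are continuous in $\chi$, and odd polynomials are dense in $C(\Sigma)$. Hence, for every $w$ and $U$, the Navier--Stokes equation gives the wrong diffusive correction for some polynomial conserved charge.

\section{Discussion}\label{secdisc}

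This section is interpretative and is not used in the proofs.

\subsection{Direct and indirect scattering}

Think of the $\chi$-characteristic as a tracer. Then $s_{y'}(\chi')$ equals $\pm1$ if a soliton $\chi'$ started at $y'$ has changed sides with the tracer, and $0$ otherwise. The kernel $S$ is the response of the tracer's position, in the coordinate $z$, to an initial fluctuation at $(\chi',y')$. Its first term in \eqref{S} is a dressed scattering shift. Its second term is indirect. A fluctuation displaces other solitons, and in an inhomogeneous gas this changes the medium through which the tracer moves. Solitons that never meet the tracer contribute in this way.

Formula \eqref{NS} is what \eqref{Theta} becomes if each collision contributes independently, with the dressed shift at the time of the collision. The two weights coincide when the background is homogeneous, which explains why Navier--Stokes describes linear response. The coefficient $\Gamma$ involves a triangle of three mutually scattering solitons.

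\subsection{Long-range correlations}

The comparison with \cite{HBDD} that follows is formal. Let $\Delta(\chi)$ be the fluctuation of the tracer's displacement, and $\delta n_0$ the initial white noise in $n$. The linearised Euler field is $\delta n=\delta n_0+\p_c\nu\,\Delta$. Formula \eqref{twoterm} below says that
\[
\Theta=\Cov(\delta n_0,\Delta)+\tfrac12\p_c\nu\Var\Delta,
\]
with kernels evaluated symmetrically at their jumps. Along the characteristic we have $\dot\Delta(\chi)=-\Gd[p\,(v(\chi)-v)\,\delta n](\chi)$. Hence
\[
\dot\Theta(\chi)=-\int\Gd(\chi,\chi')\,p(\chi')\big(v(\chi)-v(\chi')\big)\Cov\big(\delta n(\chi),\delta n(\chi')\big)\dd\chi'.
\]
The corresponding current is the second variation of the Euler current, contracted with the symmetrised long-range correlations. This is the mechanism proposed in \cite{HBDD}. No other source of fluctuations enters, in agreement with \cite{Noise}.

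\section{Proofs}\label{secproofs}

\subsection{Dressing and the Euler solution}\label{pfdress}

We prove Lemma \ref{dressing}. The kernel $G(\xi,\chi')$ is the Green function of the half-plane ${\rm Re}\,\xi>0$, so $G$ is positive semi-definite on $L^2(\Sigma)$. It maps $L^2(\Sigma)$ compactly into $C(\Sigma)$. The formula
\[
R=1-G\sqrt n\,(1+\sqrt n\,G\sqrt n)^{-1}\sqrt n
\]
and its transpose give the bounds, the continuity and the symmetry.

For positivity we use potential theory, in the spirit of \cite{KT}. Let $P_0(\xi)$ be ${\rm Re}\,\xi$ or $G(\xi,\chi)$, and let $f=R(P_0|_\Sigma)$. Put $P(\xi)=P_0(\xi)-\int G(\xi,\chi')n(\chi')f(\chi')\dd\chi'$. The integral is continuous, and vanishes on the imaginary axis and at infinity. Away from the pole of $P_0$, we have $P=f$ on $\Sigma$, and the Laplacian of $P$ is the measure $2\pi nP\,\dd\chi'$ on $\Sigma$. So $P$ is superharmonic on $\{P<0\}$, and this set is empty by the minimum principle. Thus $P$ is non-negative, and subharmonic off the pole.

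Suppose that $P(\chi_0)=0$ for some $\chi_0\in\Sigma$. Let $M(r)$ be the mean of $P$ over a small circle of radius $r$ about $\chi_0$. Jensen's formula and the Poisson kernel bound give
\[
M(r)=\int_{-r}^r(nP)(\chi_0+s)\log\frac r{|s|}\,\dd s\le n_*M(r)\int_{-r}^r\frac{r+|s|}{r-|s|}\log\frac r{|s|}\,\dd s\le CrM(r),
\]
where $n=0$ off $\Sigma$. So $P$ vanishes near $\chi_0$. Being harmonic off $\Sigma$, it then vanishes identically. This is impossible because $P$ is unbounded. \qed

\medskip
Solutions of \eqref{TBA} and \eqref{fixed} exist by Schauder's theorem. For \eqref{TBA}, apply it to $n\mapsto\re^{w-U\chi-Gn}$ on $\{0\le n\le\re^{w-U\chi}\}$. For \eqref{fixed}, apply it to $z\mapsto V-G\mathcal N(\cdot,z)$. The difference of two solutions, in the unknown $\log n$ or $z$, is annihilated by $1+G\tilde n$ for a bounded difference quotient $\tilde n\ge0$. This gives uniqueness. Smoothness follows from the implicit function theorem in $C(\Sigma)$.

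\subsection{The heights and their compensators}

From now on $V$ is one of the functions $V_{x,t}$, and $c$ is measured in units of $\ell$. Hats mark random counterparts of the objects of Section \ref{seceuler}. Define
\begin{gather}
\hat z_V(\chi)=\frac{Z_\chi(\ell V)}\ell,\quad g(\chi)=\frac1\ell\sum_iG(\chi,\chi_i),\quad\alpha(\chi)=\frac1\ell\int U''(y)(A_\chi-1)\Phi(\ell V_{y,0})\,\dd y,\notag\\
\hat\nu(\chi,c)=\exp\Big(w(\chi)-\alpha(\chi)-\frac\gamma2g(\chi)-\frac12\int U''(y)\,|\hat z_y(\chi)-c|\,\dd y\Big),\label{nuhat}\\
\hat N_V(\chi)=\frac12\int\sgn\big(\hat z_V(\chi)-c\big)\,\hat\nu(\chi,c)\,\dd c,\qquad\hat n_y(\chi)=\hat\nu\big(\chi,\hat z_y(\chi)\big).\notag
\end{gather}
We have $g\prec1$ and $\alpha\prec\ell^{-1}$. By \eqref{Z} and \eqref{mono}, $0\le\p_y\hat z_y\le\chi$, and $\hat z_y-y\chi$ decreases from $g/2$ to $-g/2$. Subscripts $\pm\infty$ denote limits as $y\to\pm\infty$. Our uniform estimates pass to these limits by dominated convergence.

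By \eqref{add} and \eqref{Uform}, $\lambda(\chi,\ell c)=\hat\nu(\chi,c)\re^{-r}$, where
\[
r=\frac1{2\ell}\int U''(y)\log\big(1+\re^{-2\ell|\hat z_y-c|}\big)\dd y,\qquad|r|\le\frac C\ell,\qquad\int|r|\,\dd c\le\frac C{\ell^2}.
\]
So $\hat\nu\le C\re^{-\gamma|c|}$, and $\hat\nu$ is uniformly Lipschitz in $c$. It follows that
\begin{equation}\label{smooth}
\frac12\int\tanh\big(\ell(\hat z_V-c)\big)\lambda(\chi,\ell c)\,\dd c=\hat N_V+O(\ell^{-2}),\qquad\hat n_y\le\frac{C(1+g)^2}{(1+|y|)^2}.
\end{equation}
Define $B_V(h)=\ell^{-1}\p_h\Phi(\ell V)-(h,\hat N_V)$. Let $F$ be a function of the configuration with finite moments. Then \eqref{GNZ}, Lemma \ref{adding} and \eqref{smooth} give
\begin{equation}\label{stein}
\E[B_V(h)F]=\frac12\iint h(\chi)\,\E\Big[\tanh\big(\ell(\hat z_V-c)\big)\lambda(\chi,\ell c)\,\Dp F\Big]\dd\chi\,\dd c+O(\ell^{-2})\,\E|F|,
\end{equation}
where $\Dp$ adds the soliton $(\chi,\ell c)$. In particular $\E B_V(h)=O(\ell^{-2})$.

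\begin{lemma}\label{noise}
$B_V(h)\prec\ell^{-1/2}$.
\end{lemma}

\begin{proof}
Write $B=B_V(h)$. Both $Z_{\chi'}-V(\chi')$ and $(A_{\chi'}-1)\Phi$ are integrals of $\p_{G_{\chi'}}\Phi$ along segments. So by \eqref{addh}, adding a soliton changes each of $\hat z_V$, $\hat z_y$, $\alpha$ and $g$, at $\chi'$, by $\Op((1+G(\chi,\chi'))/\ell)$. The bound $\hat\nu\le C\re^{-\gamma|c|}$ holds before and after the addition. Hence the same estimate holds for $\Dp\hat N_V(\chi')$, and $\Dp B\prec(1+|h(\chi)|)/\ell$.

Take $F=B^{m-1}$ in \eqref{stein}, with $m$ even. Then $|\Dp F|\le C(|B|^{m-2}|\Dp B|+|\Dp B|^{m-1})$, and H\"older's inequality gives
\[
\|B\|_m^m\le C\ell^\delta\big(\ell^{-1}\|B\|_m^{m-2}+\ell^{1-m}\big)+C\ell^{-2}\|B\|_m^{m-1}.
\]
Since $\|B\|_m$ is finite, the lemma follows.
\end{proof}

We measure deviations from the Euler solution by
\begin{gather*}
\zeta_V=\hat z_V-z_V,\qquad D_V=\hat N_V-N_V,\qquad\vartheta_y=\log(\hat n_y/n_y),\qquad\epsilon_V=\zeta_V+GD_V,\\
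F_V(h)=\ell^{-1}\p_h\Phi(\ell V)-(h,N_V)=B_V(h)+(h,D_V).
\end{gather*}
By \eqref{small}, \eqref{fixed} and Lemma \ref{noise},
\begin{equation}\label{zetaF}
\zeta_V(\chi)=-F_V(G_\chi)+\Op(\ell^{-1}),\qquad\epsilon_V(\chi)=-B_V(G_\chi)+\Op(\ell^{-1})\prec\ell^{-1/2}.
\end{equation}

\subsection{The fluctuating TBA equation and concentration}

For a function $y\mapsto f_y$ of bounded variation, set
\begin{equation}\label{T}
\T_yf=\frac12\int\sgn(y-y')U''(y')(f_{y'}-f_y)\,\dd y'+\frac\gamma2(f_\infty-f_{-\infty})=-\frac12\int\sgn(y-y')U'(y')\,\dd f_{y'}.
\end{equation}
The second form follows by integration by parts, when $f$ is continuous at $y$. The first form is an integral of $f$ against a measure of uniformly bounded mass. So $\T_y$ preserves $\prec$ bounds and commutes with $\E$.

\begin{lemma}[Fluctuating TBA]\label{ftba}
For every configuration, $\vartheta_y=\T_y\zeta-\alpha$ and $\hat n_y-n_y=\T_yD$. Hence
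\begin{equation}\label{exactTBA}
\vartheta_y+G(\hat n_y-n_y)=\T_y\epsilon-\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Since $\hat z_y$ is non-decreasing, \eqref{nuhat} at $c=\hat z_y$ reads
\[
\log\hat n_y=w-U(y)\chi-\alpha+\T_yf,\qquad f_{y'}=\hat z_{y'}-y'\chi.
\]
Differentiating gives $\p_y\log\hat n_y=-U'\p_y\hat z_y$. As $\p_y\hat N_y=\hat n_y\p_y\hat z_y$, we get $\p_y\hat n_y=-U'\p_y\hat N_y$. Since $\hat n_{\pm\infty}=0$, this means $\hat n_y=\T_y\hat N$. In the same way, \eqref{hydrostatic} gives $n_y=\T_yN$. Then \eqref{TBA} becomes $\log n_y=w-U(y)\chi+\T_y(-GN)$, where $-GN_{y'}=z_{y'}-y'\chi$. Subtracting proves the lemma.
\end{proof}

\begin{lemma}[Concentration]\label{conc}
Each of $\vartheta_y$, $\zeta_V$, $D_V$ and $F_V(h)$ is $\Op(\ell^{-1/2})$. For each $\chi$, so are the essential suprema over $c$ of $|\log(\hat\nu/\nu)|$ and $|\p_c\log(\hat\nu/\nu)|$.
\end{lemma}

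\begin{proof}
We have $\hat n_y-n_y=\tilde n\vartheta_y$, with $\tilde n$ between $n_y$ and $\hat n_y$. So \eqref{exactTBA} and Lemma \ref{dressing} give $\vartheta_y\prec\ell^{-1/2}$. By \eqref{smooth}, it follows that
\[
e_y:=\int_{-\infty}^y(\hat n_{y'}-n_{y'})\,\p_{y'}\hat z_{y'}\,\dd y'\prec\ell^{-1/2}.
\]
Next, $\p_yD=n_y\p_y\zeta+\p_ye$ and $\zeta=\epsilon-GD$. Thus $\p_yD=\RT_y(n_y\p_y\epsilon+\p_ye)$. Also $D_\infty+D_{-\infty}=0$. Integration by parts gives
\begin{equation}\label{Dform}
D_y=\RT_y(n_y\epsilon_y+e_y)-\frac{e_\infty}2-\frac12\int\sgn(y-y')\Big[\p_{y'}(\RT_{y'}n_{y'})\,\epsilon_{y'}+(\p_{y'}\RT_{y'})\,e_{y'}\Big]\dd y'.
\end{equation}
The operators under the integral decay exponentially in $y'$. Hence $D_y$ and $\zeta_y$ are $\Op(\ell^{-1/2})$.

The function $\zeta_y$ is uniformly Lipschitz in $y$. A grid of mesh $1/\ell$ therefore gives $\eta:=\sup_{|y|\le y_0}|\zeta_y(\chi)|\prec\ell^{-1/2}$. We have $\p_c\log\nu=-\frac12\int U''(y)\sgn(c-z_y)\dd y$. So, up to a term independent of $c$,
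\[
\log(\hat\nu/\nu)=-\frac12\int U''(y)\big(|\hat z_y-c|-|z_y-c|\big)\dd y.
\]
This expression is $O(\eta)$. So is its $c$-derivative, because only those $y$ with $|z_y-c|\le\eta$ contribute and $\p_yz_y$ is bounded below. At $c=\hat z_0$ we have $\log(\hat\nu/\nu)=\vartheta_0+O(\eta)$. This proves the bounds on $\hat\nu$.

Put $\Lambda(\chi,c)=\frac12\int\sgn(c-c')(\hat\nu-\nu)(\chi,c')\dd c'$. Both $\nu$ and $\hat\nu$ are at most $C\re^{-\gamma|c|}$, so $\sup_c(|\Lambda|+|\p_c\Lambda|)\prec\ell^{-1/2}$. For general $V$,
\begin{equation}\label{DV}
D_V=\mathcal N(\cdot,\hat z_V)-\mathcal N(\cdot,z_V)+\Lambda(\cdot,\hat z_V)=\tilde n\,\zeta_V+\Lambda(\cdot,\hat z_V),
\end{equation}
with $0\le\tilde n\le\sup\nu$. Thus $(1+G\tilde n)\zeta_V=\epsilon_V-G\Lambda(\cdot,\hat z_V)$. Lemma \ref{dressing} gives the bound on $\zeta_V$, and those on $D_V$ and $F_V(h)$ follow.
\end{proof}

We can now linearise. The following three relations hold:
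\begin{align}
\vartheta_y&=R_y\T_y\epsilon+\Op(\ell^{-1}),\label{lin1}\\
(\hat\nu-\nu)(\cdot,z_y)&=n_y\big(\vartheta_y+U'(y)\zeta_y\big)+\Op\big(\ell^{-1}\re^{-\gamma|z_y|}\big),\label{lin2}\\
F_V(h)&=B_V(R_Vh)+\big(R_Vh,\Lambda(\cdot,z_V)\big)+\Op(\ell^{-1}).\label{lin3}
\end{align}
The first comes from \eqref{exactTBA}. The second comes from $\log\hat\nu(\cdot,\hat z_y)-\log\hat\nu(\cdot,z_y)=-U'(y)\zeta_y+\Op(\ell^{-1})$. For the third, \eqref{DV} gives $D_V=n_V\zeta_V+\Lambda(\cdot,z_V)+\Op(\ell^{-1})$. Moreover, $h=R_Vh+Gn_VR_Vh$ and \eqref{zetaF} give $F_V(h)=F_V(R_Vh)-(R_Vh,n_V\zeta_V)+\Op(\ell^{-1})$.

\subsection{Two-point functions}

\begin{lemma}[Mean response]\label{response}
For test functions $a,b$, for $\chi\in\Sigma$ and for $|s|\le1$,
\begin{equation}\label{meanhess}
\E\,\p_a\p_b\Phi(\ell V+sG_\chi)=(a,n_VR_Vb)+\Op(\ell^{-1/2}).
\end{equation}
Moreover,
\begin{equation}\label{means}
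\E\,\p_bZ_\chi(\ell V)=R_Vb(\chi)+\Op(\ell^{-1/2}),\quad\E(A_\chi-1)\p_b\Phi(\ell V)\prec\ell^{-1/2},\quad\E\,\epsilon_V\prec\ell^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_s=\p_a\p_b\Phi(\ell V+sG_\chi)$. By \eqref{Phi}, $\dd X_s/\dd s=-\sum_iG(\chi,\chi_i)\p_{c_i}X_s$. Integrate by parts in the $c_i$ under \eqref{measure}. By \eqref{Uform} there are no boundary terms, and
\[
\frac{\dd}{\dd s}\E X_s=\E[X_sW],\qquad W=\frac1\ell\int U''(y)\,\p_{G_\chi}\Phi(\ell V_{y,0})\,\dd y.
\]
The same identity with $X_s=1$ gives $\E W=0$. So $W\prec\ell^{-1/2}$ by Lemma \ref{conc}, and $\E X_s-\E X_0\prec\ell^{-1/2}$.

Put $f(\chi)=\E\,\p_bZ_\chi(\ell V)$. By \eqref{GNZ} and Lemma \ref{conc},
\[
\E X_0=\int a(\chi)\,\E\Big[\p_bZ_\chi(\ell V)\,\frac\ell2\int\sech^2\big(\ell(\hat z_V-c)\big)\lambda(\chi,\ell c)\,\dd c\Big]\dd\chi=(a,n_Vf)+\Op(\ell^{-1/2}).
\]
Take $a=G_\chi$ and differentiate \eqref{Z}. This gives $f=b-Gn_Vf+\Op(\ell^{-1/2})$, which proves the first claim in \eqref{means} and hence \eqref{meanhess}. By \eqref{meanhess}, the function $s\mapsto\E\,\p_b\Phi(\ell V+sG_\chi)$ is affine up to $\Op(\ell^{-1/2})$. This gives the second claim. With $b=G_\chi$ and \eqref{Z}, it also gives $\E\,\epsilon_V(\chi)=-\E B_V(G_\chi)+\Op(\ell^{-3/2})$, which is the third.
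\end{proof}

\begin{lemma}[Second moments]\label{second}
Let $d_y=\frac12\sgn(Y_{V'}-y)R_{V'}k$. Up to errors $\Op(\ell^{-1/2})$,
\begin{equation}\label{secondeq}
\ell\,\E[\vartheta_yF_{V'}(k)]=\Gd_y\big[(n_{V'}-n_y)d_y\big],\qquad\ell\,\E[F_V(h)F_{V'}(k)]=\int\big(K_y^{V,h},\rho_yK_y^{V',k}\big)\dd y.
\end{equation}
\end{lemma}

\begin{proof}
Write $\cor X=\ell\,\E[XF_{V'}(k)]$, and let $\simeq$ denote equality up to $\Op(\ell^{-1/2})$. If $X\prec\ell^{-1}$, then $\cor X\simeq0$.

Take $F=F_{V'}(k)$ in \eqref{stein}, with $\ell\Dp F$ given by \eqref{addh}. By Lemma \ref{conc},
\[
\int\big|\tanh\big(\ell(\hat z_V-c)\big)-\sgn(z_V-c)\big|\dd c+\int|\lambda(\chi,\ell c)-\nu(\chi,c)|\,\dd c\prec\ell^{-1/2},
\]
and likewise for $V'$. So we may replace $\lambda$ by $\nu$, and both hyperbolic tangents by deterministic signs. The remaining random factors do not depend on $c$, and their means are given by \eqref{means}. Substituting $c=z_{y'}(\chi)$, we get
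\begin{equation}\label{b}
\cor{B_V(h)}\simeq\int h(\chi)\,b_{Y_V(\chi)}(\chi)\,\dd\chi,\qquad b_y=\frac12\int\sgn(y-y')\rho_{y'}d_{y'}\,\dd y'.
\end{equation}
In particular $\cor{\epsilon_y}\simeq-Gb_y$. By \eqref{T} and \eqref{hydrostatic},
\[
\T_yb=\frac{R_{V'}k}4\int\sgn(y-y')\sgn(Y_{V'}-y')\,\p_{y'}n_{y'}\,\dd y'=-(n_{V'}-n_y)d_y.
\]
Together with \eqref{lin1}, this proves the first formula. It can be rewritten as $d_y+\cor{\vartheta_y}\simeq K_y$, where $K_y=K_y^{V',k}$. Indeed, for any $V$,
\begin{equation}\label{resolvent}
R_y(1+Gn_V)=1+\Gd_y(n_V-n_y).
\end{equation}

Put $\xi_y=b_y+\cor{\Lambda(\cdot,z_y)}$, so that $\xi_\infty+\xi_{-\infty}=0$. By \eqref{lin3}, \eqref{b} and \eqref{zetaF},
\begin{equation}\label{Fxi}
\cor{F_V(h)}\simeq\int R_Vh(\chi)\,\xi_{Y_V(\chi)}(\chi)\,\dd\chi,\qquad\cor{\zeta_y}\simeq-\Gd_y\xi_y.
\end{equation}
Now \eqref{lin2} and \eqref{hydrostatic} give $\p_y\xi_y\simeq\rho_yK_y+(\p_yn_y)\Gd_y\xi_y$, with an error that decays exponentially in $y$. Since $\p_y\RT_y=-\RT_y(\p_yn_y)\Gd_y$, this says that $\p_y(\RT_y\xi_y)\simeq\RT_y\rho_yK_y$. Hence
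\[
\xi_y\simeq(1+n_yG)\,\frac12\int\sgn(y-y')\RT_{y'}\rho_{y'}K_{y'}\,\dd y'.
\]
At $y=Y_V(\chi)$ we have $n_y(\chi)=n_V(\chi)$. So \eqref{Fxi} becomes
\[
\cor{F_V(h)}\simeq\int\Big(\tfrac12\sgn(Y_V-y')R_Vh,\ (1+n_VG)\RT_{y'}\rho_{y'}K_{y'}\Big)\dd y'.
\]
Transposing the operators gives the second formula.
\end{proof}

\subsection{The mean at time zero}

In this subsection and the next, $\approx$ denotes equality up to $\Op(\ell^{-3/2})$.

\begin{lemma}[No initial correction]\label{initial}
$\E D_y\approx0$ and $\E\,\zeta_y\approx0$.
\end{lemma}

\begin{proof}
By \eqref{Dform} and $\E\,\epsilon_y\approx0$, it suffices to prove $\E\,e_y\approx0$.

We first record some moments. Fix $\chi$, and put $\varrho(y)=(\rho_y,(R_yG_\chi)^2)$ and $J(y)=(G_\chi,n_yR_yG_\chi)$. Then $J(\pm\infty)=0$, and $J'=-U'\varrho$ by \eqref{hydrostatic}. Lemma \ref{second} and \eqref{zetaF} give, at $\chi$,
\[
\E[\zeta_y\zeta_{y'}]\approx\frac1{4\ell}\int\sgn(y-y'')\sgn(y'-y'')\varrho(y'')\,\dd y''.
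\]
We have $\vartheta_y=\T_y\zeta-\alpha$, and $\T_y$ maps $\sgn(\cdot-y'')$ to $-\sgn(y-y'')U'(y'')$. Therefore
\begin{equation}\label{moments}
\E\,\zeta_y^2\approx\frac1{4\ell}\int\varrho,\qquad\E[\vartheta_y\zeta_y]\approx-\frac1{4\ell}\int U'\varrho=0,\qquad\E\,\vartheta_y^2\approx\frac1{4\ell}\int U'^2\varrho.
\end{equation}
On the other hand, Taylor's formula and \eqref{meanhess} give
\[
\E\,\alpha\approx\frac1{8\ell}\int U''J=\frac1{8\ell}\int U'^2\varrho\approx\frac12\E\,\vartheta_y^2.
\]

Next we compute the mean of $\hat n_y$. By \eqref{smooth},
\begin{equation}\label{cubic}
\hat n_y-n_y=n_y\big(\vartheta_y+\tfrac12\vartheta_y^2\big)+\Op\big(\ell^{-3/2}(1+|y|)^{-2}\big).
\end{equation}
Put $\beta_y=\E(\vartheta_y+\frac12\vartheta_y^2)$. The mean of \eqref{exactTBA} reads $(1+Gn_y)\beta_y\approx\frac12\E\,\vartheta_y^2-\E\,\alpha\approx0$. So $\beta_y\approx0$. Since $\p_y\hat z_y=p_y+\p_y\zeta_y$ is bounded, \eqref{cubic} now gives
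\[
\E\,e_y\approx\E\int_{-\infty}^yn\,\big(\vartheta+\tfrac12\vartheta^2\big)\,\zeta'\,\dd y',
\]
where primes on $\zeta$ and $\vartheta$ denote derivatives in position.

By Lemma \ref{ftba}, $\vartheta'=-U'\zeta'$. This gives the exact identities
\begin{align*}
\vartheta\zeta'&=\big(\vartheta\zeta+\tfrac12U'\zeta^2\big)'-\tfrac12U''\zeta^2,\\
\vartheta^2\zeta'&=\big(\vartheta^2\zeta+U'\vartheta\zeta^2+\tfrac13U'^2\zeta^3\big)'-U''\vartheta\zeta^2-\tfrac23U'U''\zeta^3.
\end{align*}
Multiply them by $n$ and integrate by parts, so that no random quantity is differentiated. The cubic terms are $\Op(\ell^{-3/2})$. In the quadratic terms, insert \eqref{moments}. The leading value of $\E\,\zeta_y^2$ does not depend on $y$, so the terms $(\frac12U'\zeta^2)'$ and $-\frac12U''\zeta^2$ cancel in the mean. Hence $\E\,e_y\approx0$.
\end{proof}

\subsection{The mean at later times}

Fix $V$ and $\chi$. Let $y$, $a$, $s_{y'}$ and $S_{y'}$ be as in \eqref{S}. Put $a_0=R_yG_\chi$ and
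\[
I=\big(a_0,\ \sgn(Y_V-y)(n_V-n_y)\,a\big).
\]

\begin{lemma}[Sum rule]\label{sumrule}
$I=-\int U'(y')\,(\rho_{y'},S_{y'}^2)\,\dd y'$.
\end{lemma}

\begin{proof}
Let $\phi_{y'}=(n_V-n_{y'})s_{y'}a$. It has compact support in $y'$. The factor $(n_V-n_{y'})(\chi')$ vanishes at $y'=Y_V(\chi')$, where $s_{y'}(\chi')$ jumps. So $\phi$ is Lipschitz on each side of $y$, with $\p_{y'}\phi=-(\p_{y'}n)\,sa$. Since $\p_{y'}\Gd=-\Gd(\p_{y'}n)\Gd$, we have for $y'\ne y$
\[
(\p_{y'}n,S^2)=(\p_{y'}n,s^2a^2)-\p_{y'}(\phi,\Gd\phi).
\]
Let $\phi_\pm$ be the one-sided limits of $\phi$ at $y$. Integration over $y'$ gives
\[
\int(\p_{y'}n,S^2)\,\dd y'=\big(\sgn(Y_V-y)(n_V-n_y),a^2\big)+\big(\phi_++\phi_-,\Gd_y(\phi_+-\phi_-)\big).
\]
Here $\phi_++\phi_-=\sgn(Y_V-y)(n_V-n_y)a$ and $\phi_+-\phi_-=(n_V-n_y)a$. Since $(1+Gn_V)a=G_\chi$, equation \eqref{resolvent} gives $\Gd_y(\phi_+-\phi_-)=a_0-a$. So the right-hand side equals $I$. Now use \eqref{hydrostatic}.
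\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{euler}]
We evaluate at $\chi$, where $z_V=z_y$, $N_V=N_y$ and $n_V=n_y=:n$. Put $\Delta=\hat z_V-\hat z_y=\zeta_V-\zeta_y$, so that $\Delta\prec\ell^{-1/2}$. By Lemma \ref{conc}, $\p_c\hat\nu=-nU'(y)+\Op(\ell^{-1/2})$ uniformly between $\hat z_y$ and $\hat z_V$. Hence
\[
D_V-D_y=\int_{\hat z_y}^{\hat z_V}\hat\nu\,\dd c\approx n\Delta+n\vartheta_y\Delta-\tfrac12nU'(y)\Delta^2.
\]
Take means. By Lemma \ref{initial} and \eqref{means}, $\E D_y\approx0$ and $\E\Delta\approx-G\,\E D_V$. So
\begin{equation}\label{twoterm}
\big[(1+n_VG)\,\E D_V\big](\chi)\approx n\,\E[\vartheta_y\Delta]-\tfrac12nU'(y)\,\E\Delta^2.
\end{equation}
By \eqref{zetaF}, $\Delta=F_y(G_\chi)-F_V(G_\chi)+\Op(\ell^{-1})$. By \eqref{K} and \eqref{resolvent},
\[
K_{y'}^{V,G_\chi}-K_{y'}^{V_{y,0},G_\chi}=R_{y'}(1+Gn_V)[s_{y'}a]=S_{y'}.
\]
Lemma \ref{second} therefore gives
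\[
\E\Delta^2\approx\frac1\ell\int(\rho_{y'},S_{y'}^2)\,\dd y',\qquad\E[\vartheta_y\Delta]\approx-\frac I{2\ell}.
\]
By Lemma \ref{sumrule}, the right-hand side of \eqref{twoterm} is $\approx\Theta_V(\chi)/\ell$. This holds uniformly in $\chi$, so $\E D_V\approx\ell^{-1}\RT_V\Theta_V$. Since $\E F_V(h)=(h,\E D_V)+O(\ell^{-2})$, the first formula of Theorem \ref{main} follows. The second follows from $\p_xQ_h=\ell q_h$ and an integration by parts.

The first claim of Theorem \ref{euler} is contained in Lemma \ref{conc}. The function $\Theta_V$ is uniformly bounded, so $\E F_V(h)=O(\ell^{-1})$. The second claim then follows from Lemma \ref{second}.
\end{proof}

\subsection{Comparison with the Navier--Stokes equation}

\begin{proof}[Proof of Theorem \ref{failure}]
We use $Y_s$ and $a_s$ as in \eqref{NS}, so that $a=a_t$ in \eqref{S}. The symbols $U'$, $U''$, $\rho$ and $\Gd$, when written without a position, are taken at $y$. Both $Y_s$ and $a_s-G_\chi$ are smooth in $s$ with values in $C(\Sigma)$. By \eqref{hydrostatic},
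\[
Y_s=y+s\upsilon+O(s^2),\qquad a_s=a_0+s\dot a+O(s^2),\qquad\dot a=U'\,\Gd[\rho\upsilon a_0].
\]
Put $\kappa_{y'}=(U'(y')-U'(y))\rho_{y'}=U''\rho\,(y'-y)+O((y'-y)^2)$. Write $S_{y'}=s_{y'}a_t+\Omega_{y'}$. Both terms vanish for $|y'-y|>Ct$, and $\Omega=O(t)$ uniformly. Inserting these expansions in \eqref{Theta} and \eqref{NS} gives \eqref{tsquare}.

Now assume $\upsilon\ge0$. Then $Y_s\ge y-Ct^2$ for $0\le s\le t$. So the region $y'<y$ contributes $O(t^4)$ to \eqref{Theta}. The term $\Omega^2$ also contributes $O(t^4)$. In \eqref{NS}, $\dot Y_s<0$ forces $\upsilon=O(t)$, hence $\dot Y_s=O(t)$ and $\kappa_{Y_s}=O(t^2)$. So replacing $|\dot Y_s|$ by $\dot Y_s$ costs $O(t^4)$. Using $\int_y^{Y_t}\kappa_{y'}\dd y'=\int_0^t\kappa_{Y_s}\dot Y_s\dd s$, we obtain
\[
\frac{2(\Theta-\NS)}{n_y(\chi)}=\int\dd\chi_1\Big[\int_0^t\kappa_{Y_s}\dot Y_s\,(a_t^2-a_s^2)\,\dd s+2a_t\int_y^{Y_t}\kappa_{y'}\Omega_{y'}\,\dd y'\Big]+O(t^4).
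\]
To leading order, the first inner integral is $\frac13t^3U''\rho\upsilon^2a_0\dot a$. For $y'=y+tr$ with $r>0$, we have
\[
\Omega_{y'}=-tU'\,\Gd\big[\rho\,(\upsilon-r)_+\,a_0\big]+O(t^2).
\]
The right-hand side is therefore
\[
t^3U'U''\iint(\rho a_0)(\chi_1)\,\Gd(\chi_1,\chi_2)\,(\rho a_0)(\chi_2)\,j(\upsilon_1,\upsilon_2)\,\dd\chi_1\dd\chi_2+O(t^4),
\]
where $j(\upsilon_1,\upsilon_2)=\frac13\upsilon_1^2\upsilon_2-2\int_0^{\upsilon_1}r(\upsilon_2-r)_+\dd r$. For $\upsilon_1\le\upsilon_2$,
\[
j(\upsilon_1,\upsilon_2)+j(\upsilon_2,\upsilon_1)=-\tfrac23\upsilon_1^2(\upsilon_2-\upsilon_1)+\tfrac13\upsilon_1(\upsilon_2^2-\upsilon_1^2)=\tfrac13\upsilon_1(\upsilon_2-\upsilon_1)^2.
\]
Symmetrising in $\chi_1$ and $\chi_2$ gives \eqref{tcube}.

It remains to show that $\Gamma>0$. The function $v_y$ is not a constant $v_0$, because $R_y(4\chi^3-v_0\chi)\ne0$. So the continuous function $\upsilon\ge0$ takes two distinct positive values. Since $\rho>0$ and $\Gd>0$ by Lemma \ref{dressing}, we conclude that $\Gamma>0$.
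\end{proof}

\section{Conclusion}\label{secconc}

We have obtained the hydrodynamics of a dense KdV soliton gas to diffusive order, from a local-equilibrium state and at all times. The term of order $1/\ell$ is given by \eqref{Theta}. It depends only on the Euler solution and its linearisation, and it is not the Navier--Stokes term.

Our class of initial states has a real restriction. The weight $w$ is arbitrary, but only the potential conjugate to $u$ varies in space. This is used in \eqref{Uform}, where two integrations by parts express $\mathcal U$ through $\Phi$ itself. For other charges one derivative of $\Phi$ remains, and a clustering estimate seems necessary. We also keep the spectrum away from zero and include no radiation.

The conjecture recalled in \cite{Doy}, that the semiclassical Bethe equations describe all orders of hydrodynamics, remains open. The identity \eqref{exactTBA} is exact and could be expanded further. At the next order, however, one would need microscopic correlations of the second derivatives of $\Phi$, which do not enter at the order treated here.

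\end{document}
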